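\documentclass{amsart}
\usepackage{amsmath,amssymb}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\numberwithin{equation}{section}

\begin{document}
\title{Tracial stability for hyperbolic groups}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We show that if the full $C^*$-algebra of a torsion-free hyperbolic group is
$II_1$-factor tracially stable, then zero lies in the spectrum of the
Laplacian on its square summable $1$-cochains. We deduce that this stability
fails for random groups at every density $0<d<1/2$, and for all torsion-free
cocompact lattices in noncompact simple Lie groups with trivial center, apart
from $PSL_2(\mathbb R)$ and $PSL_2(\mathbb C)$. The obstruction is a local
rigidity theorem in the tracial $2$-norm which does not require property (T).
Its proof rests on a new trace norm inequality for von Neumann algebras of
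hyperbolic groups.
\end{abstract}
\maketitle
\tableofcontents

\section*{Introduction}

When can an approximate solution of a system of noncommutative equations be
corrected to an exact one? Hadwin and Shulman \cite{HS1} posed this question
with errors measured by $\|x\|_2=\tau(x^*x)^{1/2}$, where $\tau$ is a trace.
If a small correction is always possible in $II_1$ factors, they call the
universal $C^*$-algebra of the system \emph{$II_1$-factor tracially stable}.
This property follows from each of their notions of $W^*$-factor, $W^*$-,
real rank zero and $C^*$-tracial stability. Nuclear $C^*$-algebras have it,
and for them \cite{HS1} also characterizes stability in matrix algebras.
Beyond the nuclear case the basic examples are the algebras $C^*(\Gamma)$ of
nonamenable groups.

Free groups are clearly stable. There are positive results for one-relator
groups with nontrivial center \cite{HS2} and for graph products \cite{Sp},
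and \cite{FW} treats a weaker form of stability. On the negative side, Becker
and Lubotzky \cite{BL} showed that property (T) is an obstruction: a large
corner of a rigid representation is an approximate representation which
cannot be corrected. The rigidity in question goes back to Connes \cite{Co}.
Variants of property (T) were combined with projective representations in
\cite{ISW,Do,DV}, and Ioana \cite{Io} proved instability for
$\mathbb F_2\times\mathbb F_2$.

These arguments use some form of property (T), or commuting nonamenable
subgroups. Hyperbolic groups have no such subgroups, and many of them have
the Haagerup property. We find an obstruction which depends only on the
regular representation. Say that a finitely presented group has a
\emph{spectral gap in degree one} if the Laplacian on the square summable
$1$-cochains of its Cayley complex is invertible.

\medskip
\noindent\textbf{Theorem \ref{main}.} \textit{Suppose $\Gamma$ is a
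torsion-free noncyclic hyperbolic group with a spectral gap in degree one.
Then $C^*(\Gamma)$ is not $II_1$-factor tracially stable. If
$H^2(\Gamma,\mathbb R)\ne0$, stability fails even when the factors may be
replaced by nearby amplifications.}
\medskip

We obtain this in section 3 from an analogue of Weil's local rigidity theorem
\cite{We}. A special case of Theorem \ref{rigid} says that every projective
representation of such a group in $L(\Gamma)$ which is $\|\cdot\|_2$-close to
the regular one on the generators is, up to scalars, unitarily conjugate to
it.

Weil's argument linearizes the relations. In the $2$-norm this is not
possible, because a small perturbation may have large operator norm on a
projection of small trace. Section 2 controls such perturbations. Here $u_g$
are the canonical unitaries of $L(\Gamma)$ and $|g|$ is word length.

\medskip
\noindent\textbf{Theorem \ref{ineq}.} \textit{Suppose $\Gamma$ is a
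torsion-free noncyclic hyperbolic group and $\varepsilon>0$. Then, for all
$r$ and all $x,y\in L(\Gamma)$,}
\[
\Big(\sum_{|g|\le r}\|xu_gy\|_1^2\Big)^{1/2}\le
C_\varepsilon e^{\varepsilon r}\|x\|_2\|y\|_2
+C_{\varepsilon,r}\|x\|_1\|y\|_2 .
\]

The proof adapts to hyperbolic groups the Cotlar identity which Mei and
Ricard \cite{MR} found for free groups. In section 4 we turn to lattices.

\medskip
\noindent\textbf{Theorem \ref{lattices}.} \textit{Suppose $G$ is a connected
noncompact simple Lie group with trivial center, other than
$PSL_2(\mathbb R)$ and $PSL_2(\mathbb C)$. If $\Gamma$ is a torsion-free
cocompact lattice in $G$, then $C^*(\Gamma)$ is not $II_1$-factor tracially
stable.}
\medskip

The new cases are real hyperbolic lattices in dimension at least $4$ and
complex hyperbolic lattices in complex dimension at least $2$. The last
section shows that a typical system of group relations is unstable.

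\medskip
\noindent\textbf{Theorem \ref{random}.} \textit{Suppose $0<d<1/2$. With
probability tending to $1$, a random group $\Gamma$ at density $d$ has a
spectral gap in degree one, and $C^*(\Gamma)$ is not $II_1$-factor tracially
stable, even up to amplification.}
\medskip

For $d<1/6$ these groups have the Haagerup property and are residually finite
\cite{OW,Ag}. Our obstruction is also different from the free entropy
obstruction of \cite{HS1}, which needs $\delta_0>1$. Indeed the gap forces
the first $L^2$-Betti number to vanish, so the canonical trace has
$\delta_0=1$ when it is embeddable; see \cite{Shl}.

We do not decide matricial tracial stability for these groups, since our
approximate representations live in nonamenable factors. The method also
leaves open the lattices in $PSL_2(\mathbb C)$, which have no gap.

\section{Preliminaries}

\noindent\textbf{1.1. Tracial stability.}
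We fix a free ultrafilter $\alpha$ on $\mathbb N$. Limits in $k$ and
ultraproducts are taken along $\alpha$, and ``most $k$'' refers to a set in
$\alpha$. A separable unital $C^*$-algebra $\mathcal A$ is $II_1$-factor
tracially stable if each unital $*$-homomorphism from $\mathcal A$ to a
tracial ultraproduct $\prod^\alpha N_k$ of $II_1$ factors is induced by
unital $*$-homomorphisms $\mathcal A\to N_k$, defined for most $k$
\cite{HS1}.

For a normalized $2$-cocycle $\sigma:\Gamma\times\Gamma\to\mathbb T$, the
twisted group von Neumann algebra $L_\sigma(\Gamma)$ is generated by
unitaries with $u_gu_h=\sigma(g,h)u_{gh}$ and $\tau(u_g)=0$ for $g\ne1$. We
identify its $L^2$-space with $\ell^2(\Gamma)$ by writing $x=\sum x(g)u_g$.

\medskip
\noindent\textbf{1.2. Harmonic cocycles.}
Suppose $\Gamma$ is finitely presented, with generating set $S$. A unitary
representation $\rho$ is \emph{tempered} if it is weakly contained in the
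regular representation $\lambda$. Ultraproducts of tempered representations
are tempered. A map $c$ with $c(gh)=c(g)+\rho(g)c(h)$ is a \emph{harmonic
cocycle} if $\sum_{s\in S}(c(s)+c(s^{-1}))=0$.

Let $d_0=(s-1)_{s\in S}$, let $d_1$ be the matrix of Fox derivatives of the
relators, and put $\Delta_1=d_0d_0^*+d_1^*d_1$. The map
$c\mapsto(c(s))_{s\in S}$ identifies the harmonic cocycles with
$\ker\rho(\Delta_1)$. A spectral gap in degree one means that
$\lambda(\Delta_1)$ is invertible. Equivalently, \emph{no tempered
representation has a nonzero harmonic cocycle}; for the less obvious
implication use an ultrapower of $\lambda$. For the fundamental group of a
closed manifold, the gap is equivalent to invertibility of the Laplacian on
the square integrable $1$-forms of the universal cover (see \cite{Lo}).

The following argument is from \cite{CHH}.

\begin{lemma}\label{chh}
Suppose $\sum_{|g|\le r}|\langle\rho(g)\xi,\xi\rangle|^2$ grows
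subexponentially in $r$ for every $\xi$. Then $\rho$ is tempered.
\end{lemma}

\begin{proof}
For $f\in\mathbb C\Gamma$ the Cauchy--Schwarz inequality gives
\[
\langle\rho(f^*f)^n\xi,\xi\rangle\le e^{o(n)}\|(f^*f)^n\|_{\ell^2}
\le e^{o(n)}\|\lambda(f)\|^{2n}.
\]
So every spectral measure of $\rho(f^*f)$ is supported in
$[0,\|\lambda(f)\|^2]$.
\end{proof}

\noindent\textbf{1.3. Hyperbolic groups.}
Until the end of section 3, $\Gamma$ is torsion-free, hyperbolic and not
cyclic. It is then nonamenable, and nontrivial elements have cyclic
centralizers. Hence $L_\sigma(\Gamma)$ is a $II_1$ factor. The representation
$\operatorname{Ad}u$ on $\ell^2(\Gamma\setminus\{1\})$ is tempered, being a
sum of representations induced from cyclic groups. We need three more
standard facts, for which we refer to \cite{dlH} and \cite{GH}.

\emph{Rapid decay.} If $f$ is supported on $\{|g|=j\}$, then
$\|\lambda(f)\|\le C(1+j)^C\|f\|_{\ell^2}$. Taking absolute values of
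coefficients gives the same bound in every $L_\sigma(\Gamma)$.

\emph{H\"older functions.} Put $(a|b)=\frac12(|a|+|b|-|a^{-1}b|)$. Call
$f:\Gamma\to\mathbb R$ H\"older if $|f(a)-f(b)|\le Ce^{-\beta(a|b)}$ for some
$C,\beta>0$. These functions extend continuously to
$\overline\Gamma=\Gamma\cup\partial\Gamma$ and are dense in
$C(\overline\Gamma,\mathbb R)$.

\emph{Shadows.} Let $O(h)\subset\partial\Gamma$ consist of the endpoints of
the geodesic rays from $1$ which pass within a fixed large distance of $h$.
Thinness of triangles gives the following.
\begin{enumerate}
\item[(S1)] The shadows $O(h)$ with $|h|=j$ can be divided into a bounded
number of families of pairwise disjoint sets, the bound not depending on $j$.
\item[(S2)] Cut a geodesic word for $g$ after $j$ letters, as $g=g_jg_j'$.
Then the sets $O(g_j)\cap gO(g_j'^{-1})$, $0\le j\le|g|$, cover
$\partial\Gamma$.
\end{enumerate}
For (S1), two elements of equal length whose shadows meet are at bounded
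distance. For (S2), given $\zeta\in\partial\Gamma$, take $g_j$ near the
center of the triangle $1,g,\zeta$.

\section{A trace norm inequality}

Let $N=L_\sigma(\Gamma)$. No constant in this section depends on $\sigma$.
For a H\"older function $f$ put
\[
P_fu_g=f(g)u_g,\qquad Q_fu_g=f(g^{-1})u_g .
\]
Thus $P_f$ reads the beginning of a word and $Q_f$ reads its end. We have
$(P_fx)^*=Q_f(x^*)$. Define
\[
E(x,y)=(P_fx)(Q_{f'}y)-P_f(xQ_{f'}y)-Q_{f'}((P_fx)y)+P_fQ_{f'}(xy).
\]

\begin{lemma}\label{cotlar}
Suppose $f,f'$ are H\"older. Then $P_f$ and $Q_f$ are bounded on $L^p(N)$ for
$2\le p<\infty$, and $\|E(x,y)\|\le C_{f,f'}\|x\|_2\|y\|_2$ for
$x,y\in L^4(N)$.
\end{lemma}

\begin{proof}
First let $x,y$ be finitely supported. The coefficient of $E(x,y)$ at $g$ is
\[
\sum_{ab=g}\sigma(a,b)x(a)y(b)\,(f(g)-f(a))\,(f'(g^{-1})-f'(b^{-1})).
\]
If $ab=g$, then $(g|a)+(g^{-1}|b^{-1})=|g|$. So this coefficient has modulus
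at most $Ce^{-\beta|g|}\sum_{ab=g}|x(a)||y(b)|$. By rapid decay and duality,
the last sum has $\ell^2$-norm at most $C(1+j)^C\|x\|_2\|y\|_2$ on
$\{|g|=j\}$. A second use of rapid decay, followed by summation over $j$,
bounds the operator norm of $E(x,y)$.

Now we use Cotlar's doubling argument. Suppose $P_f$, and hence $Q_f$, has
norm $A$ on $L^p$. Taking $f'=f$ and $y=x^*$ gives
\begin{equation}\label{double}
\|P_fx\|_{2p}^2\le2A\|x\|_{2p}\|P_fx\|_{2p}+A^2\|x\|_{2p}^2+\|E(x,x^*)\|_p ,
\end{equation}
so $P_f$ is bounded on $L^{2p}$. Start at $p=2$ and interpolate. The estimate
for $E$ extends to $L^4$ by continuity.
\end{proof}

The error $E$ disappears at small scales. Fix factors
$N_k=L_{\sigma_k}(\Gamma)$ and numbers $t_k>0$ with $\lim t_k=0$. For a
sequence $x=(x_k)$ with $x_k\in\bigcap_{p<\infty}L^p(N_k)$ put
\[
\|x\|_p=\lim t_k^{-1/p}\|x_k\|_p .
\]
Let $\mathcal D$ be the space of sequences for which this is finite for all
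$2\le p<\infty$, modulo those with $\|x\|_2=0$. By H\"older's inequality all
these norms pass to the quotient, and $\mathcal D$ is a $*$-algebra. The map
$x\mapsto(t_k^{-1/2}x_k)$ embeds $\mathcal D$ in the Hilbert space ultrapower
$\mathcal U$ of $\ell^2(\Gamma)$.

On $\mathcal U$ the operators $P_f$ and $Q_f$ generate two commuting
representations of $C(\overline\Gamma)$. Let $P(\cdot)$ and $Q(\cdot)$ be
their spectral measures. Left multiplication by $u_g$ satisfies
$u_gP(O)u_g^*=P(gO)$.

\begin{lemma}\label{exact}
Suppose $O\subset\overline\Gamma$ is Borel, $P=P(O)$ and $Q=Q(O)$. Then $P$
and $Q$ preserve $\mathcal D$. For $p=2,4,8,\ldots$ they are bounded for
$\|\cdot\|_p$ by a constant depending only on $p$. For $x\in\mathcal D$,
\begin{equation}\label{id}
(Px)(Px)^*=P\big(x(Px)^*\big)+Q\big((Px)x^*\big)-PQ(xx^*).
\end{equation}
\end{lemma}

\begin{proof}
By Lemma \ref{cotlar}, $P_f$ and $Q_f$ act on $\mathcal D$. For
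$x,y\in\mathcal D$ we have $\|E(x_k,y_k)\|=O(t_k)$, so $E(x,y)=0$ in
$\mathcal D$. Thus \eqref{double} holds in $\mathcal D$ without its last
term. For $0\le f\le1$ it gives bounds on $P_f,Q_f$ depending only on $p$.

Given finitely many vectors of $\mathcal U$, choose H\"older functions
$0\le f_j\le1$ which converge to $1_O$ almost everywhere for their spectral
measures. If $x\in\mathcal D$ is one of these vectors, then $P_{f_j}x\to Px$
in $\mathcal U$, with uniform bounds in each $\|\cdot\|_p$. A diagonal choice
of representing sequences shows that $Px$ lies in $\mathcal D$ and obeys the
same bounds. By H\"older's inequality the convergence also holds in
$\|\cdot\|_4$. The same applies to $Q$. We may therefore pass to the limit in
$E(x,x^*)=0$, first in $f$ and then in $f'$.
\end{proof}

In the next two lemmas $O_1,\ldots,O_n$ are disjoint Borel sets,
$P_i=P(O_i)$ and $Q_i=Q(O_i)$. Constants implied by $\lesssim$ depend only on
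$p$.

Suppose $w_i=P_iw_i\in\mathcal D$ and $p\ge2$ is a power of $2$. The
operators $\sum\pm P_i$ are uniformly bounded, so $\|\sum w_i\|_p$ is
comparable to $\|\sum\pm w_i\|_p$ for every choice of signs. The
noncommutative Khintchine inequality \cite{LP,PX}, applied in each $N_k$,
gives
\begin{equation}\label{kh}
\Big\|\sum w_i\Big\|_p^2\lesssim\Big\|\sum w_iw_i^*\Big\|_{p/2}
+\Big\|\sum w_i^*w_i\Big\|_{p/2}.
\end{equation}

We next show that elements whose words begin in disjoint sets have nearly
disjoint ranges. The estimate resembles the free Rosenthal inequality of
\cite{JPX}.

\begin{lemma}\label{row}
Suppose $b_i=P_ib_i\in\mathcal D$ and $p=1,2,4,\ldots$. Then
\[
\Big\|\sum b_ib_i^*\Big\|_p\lesssim\Big(\sum\|b_i\|_{2p}^{2p}\Big)^{1/p}.
\]
\end{lemma}

\begin{proof}
For $p=1$ there is equality. Let $p\ge2$ and assume the result for $p/2$. Put
$h_i=b_ib_i^*$, $A=\|\sum h_i\|_p$ and $B=(\sum\|h_i\|_p^p)^{1/p}$. By
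\eqref{id}, $h_i=P_ih_i+Q_ih_i-P_iQ_ih_i$. So
\[
h_i=w_i+w_i^*,\qquad\text{where }w_i=P_i(1-\tfrac12Q_i)h_i .
\]
Since $\|w_i\|_p\lesssim\|h_i\|_p$, the induction hypothesis gives
$\|\sum w_iw_i^*\|_{p/2}\lesssim B^2$. Also
\[
w_i^*w_i=(h_i-w_i)(h_i-w_i)^*\le2h_i^2+2w_iw_i^* .
\]
In each $N_k$, write $\sum h_i^2$ as the product of the row $(h_i^{1/2})$,
the diagonal matrix $(h_i)$ and the column $(h_i^{1/2})$. H\"older's
inequality with exponents $2p,p,2p$ gives $\|\sum h_i^2\|_{p/2}\le AB$. Now
\eqref{kh} yields $A^2\lesssim B^2+AB$, and so $A\lesssim B$.
\end{proof}

\begin{lemma}\label{cap}
Suppose $q=(q_k)$ is a sequence of projections with $\tau(q_k)=t_k$, and
$a_1,\ldots,a_n$ are sequences of unitaries. For every $\varepsilon>0$,
\[
\sum_{i=1}^n\|P_i(qa_i)\|_2^2\le C_\varepsilon n^\varepsilon .
\]
\end{lemma}

\begin{proof}
Put $x_i=qa_i$, $b_i=P_ix_i$ and $T=\sum\|b_i\|_2^2$. Note that
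$x_ix_i^*=q$, and that $q$ and $x_i$ have norm $1$ in every $\|\cdot\|_p$,
$p\ge1$. Let $e_i$ be the sequence of spectral projections of $b_ib_i^*$ for
$(n^{-4},\infty)$. Since $\|b_i\|_2\le1$, we have $\|e_i\|_p^p\le n^4$ for
all $p$, so $e_i\in\mathcal D$.

The sequence $b_i'=(1-e_i)b_i$ has operator norm at most $n^{-2}$. Hence
\[
\|b_i'\|_2^2=\langle b_i,b_i'\rangle=\langle x_i,P_ib_i'\rangle
\le\|P_ib_i'\|_4\lesssim\|b_i'\|_4\le n^{-1}.
\]
To estimate the rest of $b_i$, pair \eqref{id} with $e_i$:
\[
\|e_ib_i\|_2^2=\langle b_ib_i^*,e_i\rangle
=2\operatorname{Re}\langle a_ib_i^*,qP_ie_i\rangle
-\langle q,P_iQ_ie_i\rangle .
\]
Let $p$ be a power of $2$. By H\"older's inequality and Lemma \ref{row},
\[
\sum\|qP_ie_i\|_2^2\le\Big\|\sum(P_ie_i)(P_ie_i)^*\Big\|_p\lesssim n^{5/p}.
\]
The elements $P_iQ_ie_i$ are self-adjoint and fixed by $P_i$. So \eqref{kh}
and Lemma \ref{row} give $\|\sum P_iQ_ie_i\|_{2p}\lesssim n^{5/(2p)}$.
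Altogether
\[
T\lesssim1+T^{1/2}n^{5/(2p)}+n^{5/(2p)} .
\]
Thus $T\lesssim n^{5/p}$, and we take $p$ large.
\end{proof}

We return to the usual norms of a single factor $N$.

\begin{lemma}\label{flat}
For every $\varepsilon>0$ there is $C_\varepsilon$ with the following
property. For every $r$ there is $t>0$ such that
\[
\sum_{|g|\le r}\|qu_gy\|_1^2\le C_\varepsilon e^{\varepsilon r}\tau(q)\|y\|_2^2
\]
whenever $y\in L^2(N)$ and $q\in N$ is a projection with $\tau(q)\le t$.
\end{lemma}

\begin{proof}
Take projections $q_k\in N_k$ with traces $t_k\to0$ and unit vectors
$y_k\in L^2(N_k)$. Put $m(g)=\lim t_k^{-1/2}\|q_ku_gy_k\|_1$. It is enough to
bound $\sum_{|g|\le r}m(g)^2$ by $C_\varepsilon e^{\varepsilon r}$,
independently of these sequences.

Let $y=(y_k)\in\mathcal U$. Polar decomposition gives a sequence of unitaries
$a_g$ with $m(g)=\langle u_gy,qa_g\rangle$. The coefficients of
$t_k^{-1/2}q_ka_{g,k}$ have modulus at most $t_k^{1/2}$, so
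$P(\partial\Gamma)$ fixes $qa_g$. Define
\[
\kappa(h)=\sup_a\|P(O(h))(qa)\|_2^2,\qquad \mu(h)=\|P(O(h))y\|^2,
\]
where $a$ runs over sequences of unitaries. Refine the cover in (S2) to a
Borel partition. By covariance of $P$,
\[
m(g)\le\sum_{j=0}^{|g|}\kappa(g_j)^{1/2}\mu(g_j'^{-1})^{1/2}.
\]
The pair $(g_j,g_j')$ determines $g$ and $j$. Therefore
\[
\sum_{|g|\le r}m(g)^2\le(r+1)\sum_{|h|\le r}\kappa(h)\sum_{|h|\le r}\mu(h).
\]
By (S1), the sum of $\mu$ over each sphere is bounded. Spheres grow at most
exponentially, so by (S1) and Lemma \ref{cap} the sum of $\kappa$ over the
sphere of radius $j$ is at most $C_\varepsilon e^{\varepsilon j/2}$. The
bound follows.
\end{proof}

\begin{theorem}\label{ineq}
Suppose $\varepsilon>0$. For all $r$ and all $x,y\in L^2(L_\sigma(\Gamma))$,
\[
\Big(\sum_{|g|\le r}\|xu_gy\|_1^2\Big)^{1/2}\le
C_\varepsilon e^{\varepsilon r}\|x\|_2\|y\|_2
+C_{\varepsilon,r}\|x\|_1\|y\|_2 .
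\]
\end{theorem}

\begin{proof}
Replacing $x$ by $|x|$ and $y$ by $|y^*|$, we may assume both are positive.
Let $s_x$ be the decreasing singular value function of $x$ on $(0,1)$. Choose
projections $q_j$, $j\ge1$, which commute with $x$, sum to $1$, and
correspond to the intervals $[2^{-j},2^{1-j})$. Thus $\tau(q_j)=2^{-j}$ and
$\|xq_j\|\le s_x(2^{-j})$. The numbers $a_j=2^{-j/2}s_x(2^{-j})$ satisfy
\[
\sum a_j^2\le2\|x\|_2^2,\qquad a_j\le2^{j/2}\|x\|_1 .
\]
Define $q_l'$ and $b_l$ in the same way from $y$. Let $V$ be the size of the
ball $\{|g|\le r\}$, and let $A_{jl}$ be the $\ell^2$-norm on this ball of
$g\mapsto\|xq_ju_gq_l'y\|_1$. We must bound $\sum A_{jl}$.

Since $\|q_ju_gq_l'\|_1\le\min(2^{-j},2^{-l})$, we always have
\[
A_{jl}\le V^{1/2}2^{-|j-l|/2}a_jb_l .
\]
Lemma \ref{flat} provides $j_0$, depending on $\varepsilon$ and $r$, such
that
\[
A_{jl}\le C_\varepsilon e^{\varepsilon r/2}a_jb_l\qquad(j\ge j_0).
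\]
By the first bound, the terms with $j<j_0$ contribute at most
$C_{\varepsilon,r}\|x\|_1\|y\|_2$, and those with $|j-l|>\log_2V$ contribute
at most $C\|x\|_2\|y\|_2$. The other terms lie on $O(r+1)$ diagonals. On each
of them we use the second bound and the Cauchy--Schwarz inequality.
\end{proof}

\noindent\textbf{Remark.} The example $x=y=1$ shows that the second term is
needed. The inequality is false for $\mathbb F_2\times\mathbb F_2$, where
projections of arbitrarily small trace commute with a subgroup of exponential
growth.

\section{Local rigidity and tracial stability}

We identify $N$ with the corner $e\mathcal M_2(N)e$, where $e=1\oplus0$, and
normalize the trace by $\tau(e)=1$. A map $v$ into a unitary group is a
\emph{projective representation} if $v_gv_h\in\mathbb Tv_{gh}$ for all $g,h$.
The rescaling in the next proof is the familiar way of producing harmonic
cocycles from almost invariant vectors; see \cite{Sh}.

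\begin{theorem}\label{rigid}
Suppose $\Gamma$ is a torsion-free noncyclic hyperbolic group with a spectral
gap in degree one. For every $\varepsilon>0$ there is $\delta>0$ with the
following property. Let $N=L_\sigma(\Gamma)$, let $p\in\mathcal M_2(N)$ be a
projection, and let $v$ be a projective representation of $\Gamma$ in
$p\mathcal M_2(N)p$ with $\|v_s-u_s\|_2<\delta$ for $s\in S$. Then there is
$w\in\mathcal M_2(N)$ such that
\[
w^*w=e,\qquad ww^*\le p,\qquad\|w-e\|_2<\varepsilon,\qquad
v_gw\in\mathbb T\,wu_g\quad(g\in\Gamma).
\]
\end{theorem}

\begin{proof}
Suppose $N_k,p_k,v_k$ are counterexamples for a fixed $\varepsilon$, with
$\|v_{k,s}-u_s\|_2\to0$. Then $\|p_k-e\|_2\to0$. Let $\mathbb F$ be the free
group on $S$ and $R$ the kernel of $\mathbb F\to\Gamma$. Each
$z\in\mathbb T^S$ defines a unitary representation of $\mathbb F$ on
$H_k=p_kL^2(\mathcal M_2(N_k))e$ by
\[
\rho_k(s)\xi=z_sv_{k,s}\xi u_s^* .
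\]
The subgroup $R$ acts by scalars. Choose $z=z_k$ to minimize the bottom
$\eta_k^2$ of the spectrum of
\[
D_k=\sum_{s\in S}\big(2-\rho_k(s)-\rho_k(s)^*\big).
\]
Testing $z=1$ on the vector $p_ke$ shows that $\eta_k\to0$. So the
ultraproduct $(\rho,H)$ of the $(\rho_k,H_k)$ has a nonzero invariant vector.
Let $\zeta=(p_ke)\in H$.

\medskip
\textbf{Claim 1}: The invariant vectors of $\rho$ are the multiples of
$\zeta$. Moreover $\rho$ factors through $\Gamma$ and is tempered on
$\zeta^\perp$.

Proof: Let $H_b\subset H$ be the closure of the sequences bounded in operator
norm. It is invariant. For such a sequence $\|\xi_k-e\xi_k\|_2\to0$ and
$\|(v_{k,s}-u_s)\xi_k\|_2\to0$. So $H_b$ embeds in the ultraproduct of the
spaces $L^2(N_k)$, with $\zeta$ going to $1$. Under this embedding $\rho$
becomes $\operatorname{Ad}u$ multiplied by the character $\lim z_k$ of
$\mathbb F$. On $H_b\ominus\mathbb C\zeta$ the representation
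$\operatorname{Ad}u$ is tempered. As $\Gamma$ is nonamenable, this subspace
contains no invariant line.

Now let $\xi=(\xi_k)$ be orthogonal to $H_b$, and write
$\xi_k=w_k|\xi_k|$. Since $(w_k)\in H_b$, we have
$\|\xi_k\|_1=\langle\xi_k,w_k\rangle\to0$. For $g\in\Gamma$,
\[
|\langle v_{k,g}\xi_ku_g^*,\xi_k\rangle|
=\big|\tau\big(w_k^*v_{k,g}w_k\,|\xi_k|u_g^*|\xi_k|\big)\big|
\le\big\|\,|\xi_k|u_g|\xi_k|\,\big\|_1 .
\]
The right side no longer involves $v_k$. The modulus of a coefficient of
$\rho$ is a function on $\Gamma$, and Theorem \ref{ineq} shows that
$\sum_{|g|\le r}|\langle\rho(g)\xi,\xi\rangle|^2$ grows subexponentially.
Since $\Gamma$ has exponential growth, $H_b^\perp$ has no nonzero invariant
vector.

So the invariant vectors form the line $\mathbb C\zeta$. Hence $\lim z_k=1$,
and $R$, which acts by scalars, acts trivially. Finally $H_b^\perp$ is
tempered by Lemma \ref{chh}. This proves Claim 1.

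\medskip
There is now $a>0$ such that the spectral projection of $D_k$ for $[0,a]$ has
rank one for most $k$. Otherwise a diagonal argument would give two
orthonormal invariant vectors in $H$. So $D_k\xi_k=\eta_k^2\xi_k$ for unit
vectors $\xi_k$, whose phases can be chosen so that $(\xi_k)=\zeta$. The
minimality of $z_k$ implies $\langle\rho_k(s)\xi_k,\xi_k\rangle\ge0$ for
$s\in S$.

\medskip
\textbf{Claim 2}: $\eta_k=0$ for most $k$.

Proof: Otherwise
\[
c(g)=\big(\eta_k^{-1}(\rho_k(g)\xi_k-\xi_k)\big)_k
\]
defines a cocycle $c:\mathbb F\to H$ with $\sum_{s\in S}\|c(s)\|^2=1$. It is
harmonic, since $\eta_k^{-1}D_k\xi_k\to0$. As
$\langle\rho_k(s)\xi_k,\xi_k\rangle$ is real,
\[
\langle c(s),\zeta\rangle
=-\lim\frac{\|\rho_k(s)\xi_k-\xi_k\|^2}{2\eta_k}=0 .
\]
So $c$ takes its values in $\zeta^\perp$. For $g\in R$ the vector $c(g)$ is
also a multiple of $\zeta$, and hence is zero. Thus $c$ is a nonzero harmonic
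cocycle of $\Gamma$ in a tempered representation. This contradicts the gap
and proves Claim 2.

\medskip
For most $k$ we therefore have $v_{k,g}\xi_k\in\mathbb T\xi_ku_g$ for all
$g$. Then $\xi_k^*\xi_k\in L^1(N_k)$ commutes with every $u_g$, so it equals
$e$. Since $\lim\|\xi_k-e\|_2=0$, the element $w=\xi_k$ has all the required
properties for most $k$, a contradiction.
\end{proof}

The approximate representations in part (1) below are the corners of
\cite{BL}. Those in part (2) are the twisted regular representations used in
\cite{ISW,Do}.

\begin{theorem}\label{main}
Suppose $\Gamma$ is a torsion-free noncyclic hyperbolic group with a spectral
gap in degree one.
\begin{enumerate}
\item $C^*(\Gamma)$ is not $II_1$-factor tracially stable.
\item If $H^2(\Gamma,\mathbb R)\ne0$, there are $II_1$ factors $N_k$ and a
unital $*$-homomorphism $C^*(\Gamma)\to\prod^\alpha N_k$ which is not induced
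by representations of $\Gamma$ in $p_k\mathcal M_2(N_k)p_k$, for any
projections $p_k$ with $\lim\|p_k-e\|_2=0$.
\end{enumerate}
\end{theorem}

\begin{proof}
(1) Choose projections $p_k\ne1$ in $L(\Gamma)$ with $\tau(p_k)\to1$. Then
$g\mapsto(p_ku_gp_k)$ is a unitary representation of $\Gamma$ in
$\prod^\alpha p_kL(\Gamma)p_k$. Suppose it is induced by representations
$v_k$. For most $k$, Theorem \ref{rigid} gives $w$ with $w^*w=e$ and
$ww^*\le p_k$. This is impossible because $\tau(p_k)<1$.

(2) Choose a normalized real $2$-cocycle $\beta$ which does not vanish on
some integral $2$-cycle. Put $\sigma_k=e^{i\beta/k}$ and
$N_k=L_{\sigma_k}(\Gamma)$. Since $\sigma_k\to1$ pointwise, the canonical
unitaries define a representation of $\Gamma$ in $\prod^\alpha N_k$. Suppose
it is induced by representations $v_k$ as in the statement. For most $k$,
Theorem \ref{rigid} gives $w\ne0$ and $\chi:\Gamma\to\mathbb T$ with
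$v_{k,g}w=\chi(g)wu_g$. Then $\chi(gh)=\chi(g)\chi(h)\sigma_k(g,h)$, so
$\sigma_k$ is a coboundary. But for large $k$ its value on the chosen cycle
is not $1$.
\end{proof}

\section{Tracial stability for lattices}

\begin{theorem}\label{lattices}
Suppose $G$ is a connected noncompact simple Lie group with trivial center,
other than $PSL_2(\mathbb R)$ and $PSL_2(\mathbb C)$. If $\Gamma$ is a
torsion-free cocompact lattice in $G$, then $C^*(\Gamma)$ is not
$II_1$-factor tracially stable.
\end{theorem}

\begin{proof}
Suppose first that $G$ does not have property (T). Its symmetric space $X$ is
then real hyperbolic of dimension $n\ge4$, or complex hyperbolic of complex
dimension $n\ge2$, and $\Gamma$ is hyperbolic. In the real case the Laplacian
on square integrable $1$-forms is bounded below by $(n-3)^2/4$ \cite{Don}. In
the complex case we use Gromov's theorem \cite{Gr}: on the universal cover of
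a closed negatively curved K\"ahler manifold of complex dimension $n$, the
Laplacian on square integrable forms is invertible in every degree other than
$n$. So in both cases $\Gamma$ has a spectral gap in degree one, and Theorem
\ref{main} applies.

If $G$ has property (T), the argument is that of \cite{Co,BL}. The group
$\Gamma$ has property (T), and $L(\Gamma)$ is a factor by the Borel density
theorem. Take $p_k$ and $v_k$ as in the proof of Theorem \ref{main}(1). For
most $k$, property (T) gives a unit vector $\xi\in p_k\ell^2(\Gamma)$ with
$v_{k,g}\xi=\xi u_g$ for all $g$. Then $\xi^*\xi=1$ and $\xi\xi^*\le p_k$,
which is impossible.
\end{proof}

\noindent\textbf{Remark.} The same proof applies to the fundamental group of
any closed K\"ahler manifold of negative sectional curvature and complex
dimension at least $2$.

\section{Tracial stability for random groups}

Fix $m\ge2$ and put $q=2m-1$. A random group $\Gamma$ at density $d$ has $m$
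generators and $n=\lfloor q^{d\ell}\rfloor$ relators, chosen independently
and uniformly among the cyclically reduced words of length $\ell$. Let
$0<d<1/2$ and $\varepsilon>0$. By results of Gromov and Ollivier, the
following hold with probability tending to $1$ as $\ell\to\infty$.
\begin{enumerate}
\item[(R1)] $\Gamma$ is torsion-free, hyperbolic and not cyclic, and the
presentation is aspherical \cite{O1}.
\item[(R2)] Every reduced van Kampen diagram with $F$ faces has boundary
length at least $(1-2d-\varepsilon)\ell F$ \cite{O3}.
\item[(R3)] The sum of the generators and their inverses has norm at most
$2\sqrt q+\varepsilon$ in the regular representation \cite{O2}.
\end{enumerate}

We use only some of the relators. Choose $0<\mu<d/2$, with $d-\mu>1/4$ if
$d>1/4$. Put
\[
\theta=(1-\mu)/2,\qquad\gamma=d/10,\qquad h=\lceil\theta\ell\rceil,\qquad
j=\lfloor\gamma\ell\rfloor .
\]
Fix a reduced word $M$ of length $\ell-2h$. Call a relator \emph{special} if
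it has the form $aMb^{-1}$ with $|a|=|b|=h$. With probability tending to $1$,
the number $n'$ of special relators is within a factor $2$ of its mean, which
has order $q^{(d-\mu)\ell}$. We condition on a set of special indices of such
a size. The relators remain independent.

Write $a[k]$ for the prefix of $a$ of length $k$. Let $\nu_k$ be the
distribution in $\Gamma$ of $a[k]$, for a uniformly chosen special relator.

\begin{lemma}\label{prefix}
With probability tending to $1$, we have $\|\lambda(\nu_k)\|\le\ell^{-2}$ for
all $j\le k\le h$. The same holds with $b$ in place of $a$.
\end{lemma}

\begin{proof}
The two statements are symmetric.

\textbf{Case 1}: $d>1/4$. Let $\chi_k\in\mathbb C\Gamma$ be the sum of all
reduced words of length $k$. For $k\ge2$ we have
$\chi_{k+1}=\chi_1\chi_k-q\chi_{k-1}$. So (R3) gives
$\|\lambda(\chi_k)\|\le C_\varepsilon q^{(1/2+\varepsilon)k}$ for any
prescribed $\varepsilon>0$. By Chernoff's inequality, with probability
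tending to $1$ no word of any length $k\le h$ is a prefix of more than
$\ell^2\max(1,n'q^{-k})$ special relators. By positivity,
\[
\|\lambda(\nu_k)\|\le C_\varepsilon\ell^2q^{(1/2+\varepsilon)k}
\max(1/n',q^{-k}).
\]
For small $\varepsilon$ this is exponentially small in $\ell$, because
$j\le k\le\ell/2$ and $d-\mu>1/4$.

\textbf{Case 2}: $d\le1/4$. Here $d<\theta<1-2d$. Choose $\varepsilon>0$ with
$\theta+3\varepsilon<1-2d$, and put
\[
B_0=5+3/\gamma,\qquad B=\lceil B_0/\varepsilon\rceil,\qquad
\eta=\min(\gamma/5,\varepsilon/(2B)).
\]
Fix $k$ and a set of $K=\ell^5$ special indices. Let $w_1,\ldots,w_K$ be the
prefixes of length $k$ of these relators. Call a subword of some $w_i^{\pm1}$
a \emph{fragment}. Except with probability exponentially small in $\ell$:
\begin{enumerate}
\item[(i)] No subword of a $w_i$ of length greater than $\eta\ell$ occurs,
directly or inverted, at a second place in the $K$ chosen relators.
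\item[(ii)] In each of the other relators, any family of at most $B$ disjoint
fragments has total length at most $(d+\varepsilon)\ell$.
\end{enumerate}
Both are first moment estimates. Prescribing $t$ letters of a random relator,
as constants or in terms of letters exposed earlier, has probability
$O(q^{-t})$. The same is true outside the middle of a special relator. In (i)
there are polynomially many pairs of places, and a coincidence prescribes at
least $\eta\ell/3$ random letters. In (ii) there are polynomially many
choices of fragments and positions. The law of a nonspecial relator is at
most twice the uniform law, and that of a special one is $O(n/n')$ times the
uniform law. So the expected number of violations is at most
$\ell^{O(1)}nq^{-(d+\varepsilon)\ell}$.

We claim that (i), (ii) and (R2) force $w_1,\ldots,w_K$ to freely generate a
subgroup of $\Gamma$. By (i), at most $B$ disjoint fragments in a chosen
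relator have total length at most $k+B\eta\ell$. So in every relator their
total length is at most $(\theta+\varepsilon)\ell$. Also by (i), a nonempty
reduced product of the $w_i^{\pm1}$ reduces to a nonempty word $W$ which is a
concatenation of fragments, each of length at least $\gamma\ell/2$.

Suppose $W=1$ in $\Gamma$. A shortest nonempty subword of $W$ which is
trivial in $\Gamma$ bounds a reduced diagram $D$ homeomorphic to a disc. Let
$F$ be its number of faces. By Euler's formula, the vertices of degree at
least $3$ and the base point cut $\partial D$ into at most $4F$ arcs, each
lying on one face. Cut further at the base points of the faces, and at the
junctions of the fragments of $W$. There are at most $3F/\gamma$ junctions,
since $|\partial D|\le\ell F$. This divides $\partial D$ into at most $B_0F$
fragments. At most $\varepsilon F$ faces carry more than $B$ of them. Hence
\[
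|\partial D|\le(\theta+\varepsilon)\ell F+\varepsilon\ell F ,
\]
contrary to (R2). This proves the claim.

For free generators, $\|K^{-1}\sum\lambda(w_i)\|\le2K^{-1/2}$ \cite{AO}. By
Markov's inequality, with probability tending to $1$ the proportion of
$K$-element sets which violate (i) or (ii) for some $k$ is exponentially
small. Averaging over all $K$-element sets gives
$\|\lambda(\nu_k)\|\le3\ell^{-5/2}\le\ell^{-2}$ for large $\ell$.
\end{proof}

\begin{theorem}\label{random}
Suppose $0<d<1/2$. With probability tending to $1$, a random group $\Gamma$
at density $d$ has a spectral gap in degree one, and both conclusions of
Theorem \ref{main} hold for it.
\end{theorem}

\begin{proof}
Let $\mathbb E$ denote the average over the special relators. With
probability tending to $1$, the distribution of $(a[j],b[j])$ under
$\mathbb E$ is exponentially close, in total variation, to the uniform
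distribution on pairs of reduced words with different first letters. Indeed,
the effect of $M$ on these prefixes decays exponentially in $h-j$, and the
expected sampling error is $O((q^{2j}/n')^{1/2})$. Assume this, (R1), and the
conclusion of Lemma \ref{prefix}.

Suppose $c$ is a nonzero harmonic cocycle in a tempered representation
$\rho$. Let $s$ range over the $2m$ letters, and normalize
$\max_s\|c(s)\|=1$. Choosing phases shows that, for unit vectors $\xi,\xi'$
and $j\le k\le h$,
\begin{equation}\label{decay}
\mathbb E\,|\langle\rho(a[k])\xi,\xi'\rangle|\le\|\lambda(\nu_k)\|\le\ell^{-2},
\end{equation}
and similarly for $b$. Each special relator gives
$c(a)+\rho(a)c(M)=c(b)$. If $a_i$ is the $i$-th letter of $a$, then
\[
c(a)=c(a[j])+\sum_{k=j}^{h-1}\rho(a[k])c(a_{k+1}),
\]
and $c(b)$ expands in the same way. Pair the relation with $c(a_1)$ and
average. There are only $2m$ vectors $c(s)$, and $c(M)$ is a single vector of
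norm at most $\ell$. So \eqref{decay} gives
\begin{equation}\label{small}
\mathbb E\,\langle c(a[j])-c(b[j]),c(a_1)\rangle=O(1/\ell),
\end{equation}
with a constant depending only on $m$.

On the other hand, let $A_k(s)$ be the mean of $c$ over the reduced words of
length $k$ which start with $s$, and put $A_0(s)=0$. Harmonicity says that
$\sum_sc(gs)=2m\,c(g)$ for all $g$. Hence
$A_{k-1}+qA_{k+1}=(q+1)A_k$, and
\[
A_j(s)=(1+q^{-1}+\cdots+q^{1-j})\,c(s).
\]
The mean of $c(s')$ over $s'\ne s$ is $-c(s)/q$. Up to an exponentially small
error, the left side of \eqref{small} therefore equals
\[
(1+q^{-1}+\cdots+q^{1-j})\Big(1+\frac1q\Big)\frac1{2m}\sum_s\|c(s)\|^2
\ge\frac1{2m}.
\]
The errors do not depend on $\rho$ or $c$, so for large $\ell$ this is a
contradiction. Thus $\Gamma$ has a spectral gap in degree one.

Finally, the presentation is aspherical and has more relators than
generators, so $H^2(\Gamma,\mathbb R)\ne0$. Both parts of Theorem \ref{main}
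apply.
\end{proof}

\end{document}
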